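# Boundary layer expansions through turning points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gérard-Varet and Paul construct approximate solutions of boundary layer type under five hypotheses. One of them excludes turning points, and two postulate that the profile equations are solvable. We remove these hypotheses for strongly elliptic perturbations of a transport operator on domains that are convex along the flow. We expand the exact solution modulo $\varepsilon^\infty$ in $C^\infty(\overline\Omega)$, turning points included. The order, the dimension, the size of the system, the finite order of tangency and the number of layers are arbitrary, and layers may split on the way to a turning point. In particular we answer the question left open by Gérard-Varet and Paul for the quasigeostrophic equation in a disk.

## 1. Introduction

Theorem 1 of Gérard-Varet and Paul [GP] concerns scalar singularly perturbed boundary value problems. Under hypotheses (H1)–(H5) it produces a function of *boundary layer type* that solves the problem modulo $\varepsilon^\infty$. Such a function is a regular power series plus power series of layers of widths $\varepsilon^{\gamma_j}$. The theorem has three limitations.

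1. (H3) requires the exponents $\gamma_j$ and their multiplicities to be constant on each boundary component. If the limit operator is a vector field, this fails where the field becomes tangent to the boundary. The last section of [GP] exhibits the failure for the quasigeostrophic equation in a disk, and leaves open the structure of solutions near such *turning points*.
2. (H4) and (H5) assume that the layer equations and an infinite limit system can be solved.
3. Nothing is asserted about the exact solution.

**Best previous results.**

- For elliptic problems with an elliptic limit, layers and uniform estimates are treated by Vishik and Lyusternik [VL], Denk and Volevich [DV], and Volevich [V]. Turning points do not occur there.
- For *second-order scalar* equations, turning points have been studied by matched expansions. See Grasman [G], the complete expansions in Il'in's book [I], Shaygardanov [S2] in dimension three, and also Jung and Temam [JT]. These equations have only one layer.
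- For higher order, there are related results on conical domains [IL] and near a line of degeneracy of the limit equation [S1].
- For the fourth-order Munk model, Desjardins and Grenier [DG] obtain expansions to all orders in the time-dependent case, provided the forcing vanishes near the turning points.
- Dalibard and Saint-Raymond [DS] remove that proviso for the stationary Munk equation, on a large class of planar domains. Their approximation has error $o(\varepsilon^{1/8})$ in $L^2$ and $o(\varepsilon^{-3/8})$ in $H^2$.
- The recent arbitrary-order expansions of Dalibard and Gentil [DGe], for a stratified model, concern a flat boundary.

**What is new.** We remove all three limitations for Dirichlet problems with a first-order limit operator, under one ellipticity condition and two geometric conditions. This class contains every application in [GP] with a compact domain, including the disk. To my knowledge, no expansion to all orders at a turning point of a smooth boundary was known for equations of order greater than two, even for the Munk equation. We also allow systems and any number of interacting layers.

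We do not treat every operator allowed in [GP]. Nor do we treat the concave or flat boundary pieces allowed in [DS].

**Method.** The layer recursion is that of [VL], and the widths are read from a Newton polygon, in the spirit of [DV, GP]. Instead of matching expansions, we remove errors successively on the faces of a blow-up, following Melrose's general strategy (see [Gr]). The two main ingredients are a half-line solution operator that stays smooth when layers merge (Lemma 3), and Schwartz solvability of the model problem at a turning point (Lemma 4).

## 2. The result

Throughout, $D=-\mathrm i\partial$, $\mathbb R_+=[0,\infty)$, and $\mathcal S$ is the Schwartz class. For a matrix $p$, "$\operatorname{Re}p>0$" means that its Hermitian part is positive definite. Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$.

### 2.1 Hypotheses

Let $\Omega$ be a smooth, relatively compact domain in a Riemannian manifold of dimension $n\ge2$. For $\mathbb C^d$-valued $u$, consider

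$$A^\varepsilon u:=\Big(X+c+\sum_{j\in J}\varepsilon^{a_j}P_j\Big)u=f,\qquad u\in H^m_0(\Omega).\tag{1}$$

Here $X$ is a smooth real vector field, $c$ is a smooth matrix function, $m\in J\subset\{1,\dots,m\}$, and the $a_j$ are positive rationals. The function $f$ and the coefficients of the $P_j$ are smooth jointly in the point of $\overline\Omega$ and in $\kappa=\varepsilon^{1/N}\in[0,1]$. The integer $N$ may be replaced by any multiple. Nonzero smooth Dirichlet data reduce to (1) by subtracting an extension.

A *turning point* is a point of $\partial\Omega$ where $X$ is tangent to $\partial\Omega$. We assume:

- **(E)** $P_j$ is a differential operator of order $2j$ whose principal symbol at $\kappa=0$ has positive real part at every nonzero covector.
- **(G1)** Every orbit of $X$ leaves $\overline\Omega$ in both time directions.
- **(G2)** At each turning point there are an even integer $\nu\ge2$ and centred coordinates $(x,z,y)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$ in which $X$ is a positive multiple of $\partial_x$ and $\overline\Omega=\{x^\nu\le z\}$.

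Suppose $\Omega=\{t>0\}$ for a defining function $t$, and $X^2t<0$ at the turning points. Then (G2) holds with $\nu=2$, by the flow-box theorem and the Morse lemma with parameters. For constant $X\ne0$, this covers all bounded convex domains with positive principal curvatures. Allowing general $\nu$ covers all bounded convex real-analytic planar domains.

### 2.2 Tubes

A *tube* is a relatively open subset of $\overline\Omega$ with coordinates identifying it with

$$\{(x,z,y):\ x^\nu\le z,\ z\in I,\ y\in O\},$$

in which $X$ is a positive multiple of $\partial_x$. Here $O$ is a ball, and $I$ is either $(-z_0,z_0)$ with $z_0<1$, or an open subinterval of $(1/2,1)$.

Tubes cover $\overline\Omega$. Turning points lie in tubes of the first kind. By (G1) and (G2), any other point lies on an orbit segment that meets $\partial\Omega$ only at its two ends, transversally. Label the nearby segments by $(z,y)$, and let $x$ run affinely in time from $-\sqrt z$ to $\sqrt z$. This gives a tube of the second kind.

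Take cutoffs in $(z,y)$ on finitely many tubes and divide by their sum. We get a partition of unity $(\chi_\alpha)$ with $X\chi_\alpha=0$. By linearity, **it suffices to describe the solution when $f$ is supported in one tube**, over a compact set $K\subset I\times O$. In that tube we divide the equation by the positive function $Xx$, so that $X=\partial_x$.

### 2.3 Scales

Put

$$\rho=z^{1/\nu},\qquad s=x/\rho\in[-1,1],\qquad t_\pm=1\mp s .$$

The flow enters at $s=-1$ and exits at $s=1$. Define

$$e_j(\lambda)=a_j-(2j\nu-1)\lambda,\qquad \lambda_*=\min_{j\in J}\frac{a_j}{2j\nu-1},\qquad h=\varepsilon^{\lambda_*}.$$

Let $J_*$ be the set of minimizing $j$, and let $m_0=\max J_*$.

For $0\le\lambda\le\lambda_*$, form the lower convex hull of $(1,0)$ and the points $(2j,e_j(\lambda))$, $j\in J$. This is the Newton polygon at $\rho=\varepsilon^\lambda$. Let $\gamma_k(\lambda)$ be its slope over $[2k-1,2k]$, for $1\le k\le m$. Then

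$$\lambda_*-\lambda\le\gamma_1\le\dots\le\gamma_m,\qquad \gamma_k(\lambda_*)=0\iff k\le m_0 .\tag{2}$$

The first inequality follows from $\gamma_1=\min_j e_j/(2j-1)$.

The height of the polygon over an integer is a minimum of finitely many rational affine functions of $\lambda$. So there are rationals $0=\lambda_0<\dots<\lambda_\ell=\lambda_*$ such that every $\gamma_k$ is continuous and is affine on each $[\lambda_i,\lambda_{i+1}]$. Any function $\varphi$ with these two properties is uniquely of the form $b+b'\lambda+\sum_{0<i<\ell}b_i\min(\lambda,\lambda_i)$. Set

$$[\varphi]=\varepsilon^b\rho^{b'}\prod_{0<i<\ell}(\rho+\varepsilon^{\lambda_i})^{b_i}.\tag{3}$$

The map $\varphi\mapsto[\varphi]$ turns sums into products, and $[\varphi]\asymp\varepsilon^{\varphi(\lambda)}$ at $\rho=\varepsilon^\lambda$. We write $[\varphi]^*=\varepsilon^{\varphi(\lambda_*)}$. The layer widths and amplitudes are

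$$\delta_k=[\gamma_k],\qquad w_k=\prod_{l<k}\delta_k/\delta_l .$$

Let $\varphi_i$ be the hat function equal to $1$ at $\lambda_i$ and $0$ at the other nodes. The *slow variables* are $\sigma_i=[\varphi_i/N]$, for $0\le i\le\ell$. Thus

$$[\varphi]=\prod_i\sigma_i^{N\varphi(\lambda_i)}.\tag{4}$$

Choose $N$ so that all $Na_j$, $N\lambda_i$ and $N\gamma_k(\lambda_i)$ are integers. Then $\kappa$, $\rho$, $h/\rho$, $\delta_k$, $\delta_{k+1}/\delta_k$ and $w_k$ are monomials in $\sigma$. We regard them as functions of $\sigma$ through (4).

Let $\mathcal Q\subset[0,\infty)^{\ell+1}$ be the relatively open set of points whose vanishing coordinates are contained in some pair $\{\sigma_i,\sigma_{i+1}\}$. For small $\varepsilon_0$, put

$$\mathcal P=\{(\sigma,y)\in\mathcal Q\times O:\ \rho(\sigma)^\nu\in I,\ \varepsilon(\sigma)<\varepsilon_0\}.$$

Since $\sigma_i\asymp\varepsilon^{\varphi_i(\lambda)/N}$, we have:

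**(C)** The points $(\sigma(\rho,\varepsilon),y)$ with $\rho\ge h$, $(\rho^\nu,y)\in K$ and $\varepsilon\le\varepsilon_0/2$ lie in a compact subset of $\mathcal P$.

Finally, the *inner variables* are

$$\xi=x/h,\qquad \tau=(z-x^\nu)/h^\nu,\qquad (\xi,\tau)\in\mathbb H:=\mathbb R\times\mathbb R_+ .$$

### 2.4 Main theorem

**Theorem.** *Assume (E), (G1) and (G2). For small $\varepsilon$, problem (1) has a unique solution $u^\varepsilon$. Let $f$ be supported in a tube. Then there are profiles, independent of $\varepsilon$,*

- *$U\in C^\infty(\mathcal P\times[-1,1])$ and $V_k^\pm\in C^\infty(\mathcal P;\mathcal S(\mathbb R_+))$ for $1\le k\le m$, all vanishing where $h/\rho\ge1/2$,*
- *$W_0,W_{m_0+1},\dots,W_m\in C^\infty([0,\kappa_0)\times O;\mathcal S(\mathbb H))$ for some $\kappa_0>0$,*

*and a cutoff $\psi\in C_c^\infty(I)$, such that the functions*

$$u_{\rm out}=\rho\Big[U(\sigma,y,s)+\sum_\pm\sum_{k=1}^m\chi(t_\pm)\,w_k\,V_k^\pm\Big(\sigma,y,\frac{t_\pm}{\delta_k}\Big)\Big],\tag{5}$$

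$$u_{\rm in}=h\,\psi(z)\Big[W_0(\kappa,y,\xi,\tau)+\sum_{k>m_0}w_k^*\,W_k\Big(\kappa,y,\xi,\frac{\tau}{\delta_k^*}\Big)\Big]\tag{6}$$

*are compactly supported in the tube and satisfy*

$$\|u^\varepsilon-u_{\rm out}-u_{\rm in}\|_{C^M(\overline\Omega)}\le C_M\,\varepsilon^M\qquad\text{for every }M .$$

*In a tube of the second kind, $u_{\rm in}=0$.*

The profiles are smooth up to $\sigma_i=0$ and $\kappa=0$. Taylor's formula therefore gives a complete expansion in fractional powers of $\varepsilon$, without logarithms, in the inner region and in every zone $\rho\asymp\varepsilon^\lambda$ with $\lambda$ rational.

The proof also gives $(U,V)\sim\sum_{i\ge0}\delta_1^i(U_i,V_i)$, with each term found by solving ordinary differential equations. Let $u^{(M)}$ denote (5) with this series truncated to $i<M$. Let $p_j^0(y)$ be the principal symbol of $P_j$ at $\kappa=0$, at the point $(0,0,y)$ and the covector $dz$. Put

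$$T=\partial_\xi-\nu\xi^{\nu-1}\partial_\tau,\qquad \mathcal M_y=T+\sum_{j\in J_*}p^0_j(y)D_\tau^{2j}.$$

**Corollary.** *In the setting of the theorem:*

*(a) Away from $z=0$, the exact solution has an expansion of the form used in [GP], with exponents $\gamma_k(0)$.*

*(b) For $\rho\ge h$ we have $|u^\varepsilon-u^{(M)}|\le C_M\,\rho\,\delta_1^M$. For $\rho\le h$ we have $|u^\varepsilon|\le Ch$.*

*(c) In a tube of the first kind, $u^\varepsilon/h$ converges locally uniformly in $(\xi,\tau,y)$. For each $y$, the limit is the unique smooth $\Psi$, polynomially bounded with all its derivatives, such that*

$$\mathcal M_y\Psi=f(0,0,y)|_{\kappa=0}\ \text{ in }\mathbb H,\qquad \partial_\tau^i\Psi|_{\tau=0}=0\quad(0\le i<m_0).$$

*(d) If $f|_{\kappa=0}$ is nonzero at a turning point, then $u^\varepsilon$ is not of boundary layer type in the sense of [GP].*

By (d), the form of the expansion in [GP] must be enlarged once (H3) is dropped.

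### 2.5 The quasigeostrophic equation in a disk

After normalization, the equation of [GP, §5] reads

$$-\partial_1u-\varepsilon^a r\Delta u+\varepsilon\big({\rm Re}^{-1}\Delta^2u-\nabla^\perp u\cdot\nabla\eta_B\big)=f,\qquad u=\partial_nu=0\ \text{ on }\partial\Omega,$$

with fixed $r,{\rm Re}>0$. The Munk scaling is $a=1$, and the Stommel scaling is $a<1/3$. In the disk $\nu=2$, and $\rho$ is comparable to the distance along the coast to the turning point. The theorem applies to every smooth $f$ and every rational $a>0$. The physical layer widths $\rho^2\delta_k$ are as follows.

| Range | $h$ | Widths for $\rho\ge h$, up to constants |
|---|---|---|
| $a\ge3/7$ | $\varepsilon^{1/7}$ | $(\varepsilon/\rho)^{1/3}$ |
| $1/3<a<3/7$ | $\varepsilon^{a/3}$ | $(\varepsilon/\rho)^{1/3}$ for $\rho\ge\varepsilon^{(3a-1)/2}$; below that, $\varepsilon^a/\rho$ and $\varepsilon^{(1-a)/2}$ |
| $a\le1/3$ | $\varepsilon^{a/3}$ | $\varepsilon^a/\rho$ and $\varepsilon^{(1-a)/2}$ |

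In the Munk case the turning region has size $\varepsilon^{1/7}\times\varepsilon^{2/7}$, as dominant balance suggests. For contact of order $\nu$ its width is $\varepsilon^{\nu/(4\nu-1)}$. The exponent $1/4$ given by the frozen symbol in [GP] is reached only as $\nu\to\infty$.

## 3. Stability and formal inversion

We use Gårding's inequality and regularity up to the boundary for the Dirichlet problem for strongly elliptic systems [N]. The exponential weight below is a classical device, also used in [DS].

**Lemma 1.** *For small $\varepsilon$, problem (1) has a unique solution, and it is smooth. For smooth $u\in H_0^m$ and every $k\ge0$,*
$$\|u\|_{H^{2m+k}}\le C_k\varepsilon^{-C_k}\|A^\varepsilon u\|_{H^k}.$$

*Proof.* Let $x_\alpha$ be the coordinate $x$ of the tube carrying $\chi_\alpha$. Then $\Phi=\sum\chi_\alpha x_\alpha$ satisfies $X\Phi>0$ on $\overline\Omega$. Fix $b$ so large that
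$$\operatorname{Re}((X+c+bX\Phi)v,v)\ge2\|v\|^2\qquad(v\in H_0^1).$$
Conjugation by $e^{b\Phi}$ preserves principal symbols. Gårding's inequality for each $P_j$ therefore gives, for small $\varepsilon$,
$$\operatorname{Re}(e^{-b\Phi}A^\varepsilon e^{b\Phi}v,v)\ge\|v\|^2+c_0\varepsilon^{a_m}\|v\|_{H^m}^2\qquad(v\in H_0^m),$$
with $c_0>0$. The Lax–Milgram lemma gives unique solvability and $\|u\|\le C\|A^\varepsilon u\|$. Elliptic regularity gives smoothness and
$$\|u\|_{H^{2m+k}}\le C(\|P_mu\|_{H^k}+\|u\|)\le C\varepsilon^{-a_m}(\|A^\varepsilon u\|_{H^k}+\|u\|_{H^{2m+k-1}}).$$
Interpolate the last norm between $L^2$ and $H^{2m+k}$. ∎

In the next two lemmas, $\mathcal B$ is any relatively open subset of $[0,\infty)^a\times\mathbb R^b$.

**Lemma 2.** *Let $\mathcal E$ and $\mathcal F$ be the spaces of smooth maps from $\mathcal B$ into two Fréchet spaces, and let $\delta\in C^\infty(\mathcal B;\mathbb R)$. Let $\mathbf A=\mathbf A_0+\delta\mathbf A_1:\mathcal E\to\mathcal F$ be linear. Assume that:*

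- *$\mathbf A_0$ is $C^\infty(\mathcal B)$-linear and has a $C^\infty(\mathcal B)$-linear right inverse $\mathbf S$;*
- *$\mathbf A_1$ does not enlarge supports in $\mathcal B$, and maps $\delta^M\mathcal E$ into $\delta^M\mathcal F$ for all $M\ge0$.*

*Then for each $\mathbf f\in\mathcal F$ there is $\mathbf u\in\mathcal E$, supported in $\operatorname{supp}\mathbf f$, such that $\mathbf A\mathbf u-\mathbf f$ is **flat**, meaning that it lies in $\delta^M\mathcal F$ for every $M$.*

*Proof.* We can write $\mathbf S(-\delta\mathbf A_1\mathbf S)^i\mathbf f=\delta^i\mathbf u_i$, with $\mathbf u_i$ supported in $\operatorname{supp}\mathbf f$. (In our applications $\{\delta\ne0\}$ is dense, which makes the support property automatic; we use the lemma only in that case.) Then
$$\mathbf A\sum_{i<M}\delta^i\mathbf u_i=\mathbf f-(-\delta\mathbf A_1\mathbf S)^M\mathbf f .$$
Apply Borel's lemma in the Fréchet space of elements of $\mathcal E$ supported in $\operatorname{supp}\mathbf f$. It gives a smooth function of a real variable $r$ with Taylor series $\sum r^i\mathbf u_i$. Substituting $r=\delta$ gives $\mathbf u$ with $\mathbf u-\sum_{i<M}\delta^i\mathbf u_i\in\delta^M\mathcal E$ for all $M$. ∎

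## 4. Layers that may merge

Let $q_1,\dots,q_{m-1},\beta_1,\dots,\beta_m$ be smooth nonnegative functions on $\mathcal B$. Set $q_0=q_m=0$ and assume

$$\beta_j+q_j>0\qquad(1\le j\le m).\tag{7}$$

Let $p_1,\dots,p_m$ be smooth matrix functions with $\operatorname{Re}p_j>0$, and let $\iota=\pm1$. For $1\le l\le k$ put $r_{lk}=q_l\cdots q_{k-1}$. In the application, $r_{lk}=\delta_k/\delta_l$. With empty products equal to $1$, define for $1\le i,j,k\le m$

$$\pi_{jk}=\prod_{j<l\le k}r_{lk}^2\prod_{k<l\le j}r_{kl}^2,\qquad \pi_{0k}=r_{1k}\pi_{1k},\qquad \omega_{ik}=\prod_{i\le l<k}r_{lk}\prod_{k\le l<i}r_{kl},$$

$$L_k(\eta)=\mathrm i\,\iota\,\pi_{0k}\,\eta+\sum_{j=1}^m\beta_j\pi_{jk}\,p_j\,\eta^{2j},\qquad \Gamma_i(V)=\sum_{k=1}^m\omega_{ik}\,\partial_\theta^{i-1}V_k(0).$$

Let $\mathcal I=\{1,\dots,m\}$ if $\iota=-1$, and $\mathcal I=\{2,\dots,m\}$ if $\iota=1$.

**Lemma 3.** *Given $F_k\in C^\infty(\mathcal B;\mathcal S(\mathbb R_+))$ and $g_i\in C^\infty(\mathcal B)$, the system*

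$$L_k(D_\theta)V_k=F_k\quad(1\le k\le m),\qquad \Gamma_i(V)=g_i\quad(i\in\mathcal I)$$

*has a solution $V_k\in C^\infty(\mathcal B;\mathcal S(\mathbb R_+))$, given by a continuous $C^\infty(\mathcal B)$-linear operator. If $q_{k_0}\equiv0$ and all data with index at most $k_0$ vanish, then $V_k=0$ for $k\le k_0$.*

*Proof.* By a partition of unity it suffices to work near one point $b_0\in\mathcal B$. Split $\{1,\dots,m\}$ into *blocks* $B=\{k_1,\dots,k_2\}$ such that, at $b_0$, we have $q_{k_1-1}=q_{k_2}=0$ and $q_l>0$ for $k_1\le l<k_2$.

*Step 1: particular solutions.* We use a variant of the Seeley–Stein extension that also kills all moments. Let
$$\phi(r)=\frac{e^{\pi^2-\log^2r}\,\sin(2\pi\log r)}{\pi(1+r)} .$$
Integrating $z^ie^{-\log^2(-z)}/(1+z)$ over a keyhole contour around $\mathbb R_+$ gives $\int_0^\infty r^i\phi(r)\,dr=(-1)^i$ for every $i\in\mathbb Z$. Extend $F\in\mathcal S(\mathbb R_+)$ by
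$$EF(\theta)=\int_0^\infty\phi(r)F(-r\theta)\,dr\qquad(\theta<0).$$
The function $\phi$ decays faster than any power at $0$ and at $\infty$. Together with the identities for $i\ge0$, this shows that $E:\mathcal S(\mathbb R_+)\to\mathcal S(\mathbb R)$ is continuous. The identities for $i<0$ show that all moments of $EF$ vanish. Hence $\widehat{EF}$ vanishes to infinite order at $\eta=0$.

If $k\in B$, then $\beta_{k_2}\pi_{k_2k}>0$ at $b_0$, by (7). So near $b_0$,
$$\operatorname{Re}L_k(\eta)\ge c_0\min(\eta^2,\eta^{2m})\qquad(\eta\in\mathbb R).$$
Every derivative of $L_k(\eta)^{-1}$ in $\eta$ and the parameters is therefore $O(|\eta|^C+|\eta|^{-C})$ for some $C$. Thus $L_k^{-1}\widehat{EF_k}$ is a smooth family of Schwartz functions. Its inverse Fourier transform solves the $k$-th equation. It remains to adjust the traces by homogeneous solutions.

*Step 2: homogeneous solutions at $b_0$.* Fix a block $B$ and put $k=k_2$. Let $\mathcal N_B$ be the space of exponentially decaying solutions of $L_k(D)V=0$ at $b_0$. We claim that
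$$\mathcal N_B\ni V\mapsto(\partial^{i-1}V(0))_{i\in B\cap\mathcal I}\tag{8}$$
is bijective onto $(\mathbb C^d)^{B\cap\mathcal I}$.

At $b_0$, we have $\pi_{jk}\ne0$ exactly when $k_1-1\le j\le k$. By (7), the leading coefficient of $L_k$ is invertible. So $\dim\mathcal N_B$ is the number of zeros of $\det L_k$ in $\operatorname{Im}\eta>0$, with multiplicity.

Suppose first that $k_1>1$. Then $L_k=\eta^{2k_1-2}\widetilde L$, where $\widetilde L$ is even of degree $2|B|$. By (7), $\operatorname{Re}\widetilde L>0$ on all of $\mathbb R$. Evenness gives $\dim\mathcal N_B=d|B|$. If $V$ is in the kernel of (8), then $v=\partial^{k_1-1}V$ lies in $H_0^{|B|}$ and solves $\widetilde L(D)v=0$. Pairing with $v$ gives $v=0$, so $V=0$.

Suppose next that $k_1=1$. Deform $L_k(\eta)/\eta$ linearly to $(\mathrm i\iota+\eta^{2k-1})\,\mathrm{Id}$. Throughout the deformation, the leading coefficient and the values at all real $\eta$ remain invertible. Counting the roots of $\eta^{2k-1}=-\mathrm i\iota$ gives $\dim\mathcal N_B=dk$ if $\iota=-1$, and $d(k-1)$ if $\iota=1$. If $V$ is in the kernel of (8), pair the equation with $V-V(0)$ and integrate by parts:
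$$\frac{\iota\,\pi_{0k}}2|V(0)|^2+\sum_{j\le k}\beta_j\pi_{jk}\operatorname{Re}(p_jD^jV,D^jV)=0 .$$
Either $\iota=1$ or $V(0)=0$, so every term is nonnegative. Hence $D^kV=0$ and $V=0$. This proves the claim.

*Step 3: continuation.* By the Laplace transform, each element of a basis of $\mathcal N_B$ has the form
$$\oint e^{\mathrm i\eta\theta}L_k(b_0,\eta)^{-1}g(\eta)\,d\eta,$$
with $g$ a vector polynomial and a contour in $\operatorname{Im}\eta>0$. Replacing $b_0$ by a nearby parameter gives a smooth family of decaying homogeneous solutions. Place these in the component $V_{k_2}$.

Consider the square matrix sending the coefficients of all these solutions to $(\Gamma_i)_{i\in\mathcal I}$. At $b_0$, $\omega_{ik}$ vanishes if $k$ is in a later block than $i$, and is positive if they are in the same block. So the matrix is block triangular at $b_0$, and its diagonal blocks are invertible by Step 2. It therefore has a smooth inverse near $b_0$, which lets us adjust the traces.

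If $q_{k_0}\equiv0$, then $\omega_{ik}\equiv0$ for $i\le k_0<k$. This gives the last assertion. ∎

## 5. The model problem at a turning point

**Lemma 4.** *The map*
$$W\mapsto\big(\mathcal M_yW,\ (\partial_\tau^{i-1}W|_{\tau=0})_{1\le i\le m_0}\big)$$
*is an isomorphism $\mathcal S(\mathbb H)\to\mathcal S(\mathbb H)\times\mathcal S(\mathbb R)^{m_0}$. Its inverse preserves smooth dependence on $y$ and on further parameters.*

*Proof.* Subtracting a lift, we may assume that the boundary data vanish. Write $\mathcal M=T+P(D_\tau)$. Injectivity follows from
$$\operatorname{Re}(\mathcal MW,W)\ge c_0\|D_\tau^{m_0}W\|^2_{L^2(\mathbb H)}.$$

*Existence for compactly supported data.* Let $F\in C_c^\infty(\mathbb H)$, and regard $\xi$ as time. The form of $P(D_\tau)-\nu\xi^{\nu-1}\partial_\tau$ on $H_0^{m_0}(\mathbb R_+)$ is smooth in $\xi$, and is coercive after adding the $L^2$ product. Lions' theorem for such forms [LM, Ch. 3] gives a unique solution $W\in L^2_{\rm loc}(\mathbb R;H_0^{m_0})$ of $\mathcal MW=F$ that vanishes for $\xi\ll0$. Difference quotients in $\xi$ put every $\partial_\xi^iW$ in the same space. The equation then gives

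$$W\in C^\infty(\mathbb R;H^a\cap H_0^{m_0})\ \text{ for all }a,\qquad W=0\ \text{ for }\xi\ll0.\tag{9}$$

*Weighted estimate.* Let $W$ be any function satisfying (9), and let $F=\mathcal MW$. Fix $b\ge0$. For $K_0\ge1$ and $0<\alpha\le1$, put
$$Y=K_0+\xi^\nu+\tau,\qquad \Phi=b\log\frac{Y}{1+\alpha Y}-\xi Y^{-1/\nu},\qquad v=e^\Phi W .$$
Since $TY=0$ and $|\xi|\le Y^{1/\nu}$, we have
$$T\Phi=-Y^{-1/\nu},\qquad |\partial_\tau^i\Phi|\le C_{b,i}Y^{-i}\quad(i\ge1),$$
uniformly in $K_0$ and $\alpha$.

Let $\|\cdot\|$ be the norm of $L^2(d\tau)$. Rescaling the usual interpolation inequality to the intervals on which $Y$ doubles gives, for $0\le a<j$ and every $\vartheta>0$,
$$\|Y^{a-j}\partial_\tau^av\|\le\vartheta\|\partial_\tau^jv\|+C_\vartheta\|Y^{-j}v\|.\tag{10}$$
Also,
$$|e^{\pm\Phi}D^je^{\mp\Phi}v-D^jv|\le C\sum_{a<j}Y^{a-j}|\partial_\tau^av|.$$
Integrating by parts $j$ times and using (10), we obtain
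$$\operatorname{Re}(e^\Phi p_j^0D^{2j}e^{-\Phi}v,v)\ge c_0\|D^jv\|^2-C\|Y^{-j}v\|^2 .$$
The transport term contributes
$$\operatorname{Re}(e^\Phi Te^{-\Phi}v,v)=\tfrac12\tfrac{d}{d\xi}\|v\|^2+\|Y^{-1/(2\nu)}v\|^2 .$$
Since $Y^{-2j}\le K_0^{-1}Y^{-1/\nu}$, the negative terms are absorbed when $K_0=K_0(b)$ is large. Hence
$$\tfrac{d}{d\xi}\|v\|^2+\|Y^{-1/(2\nu)}v\|^2+c_0\|D^{m_0}v\|^2\le C\|Y^{1/(2\nu)}e^\Phi F\|^2 .$$
Integrate in $\xi$, use (10) to control $\partial_\tau v$ if $m_0>1$, and let $\alpha\to0$. This gives
$$\|Y^{b-m_0}W\|_{L^2(\mathbb H)}+\|Y^{b-m_0}\partial_\tau W\|_{L^2(\mathbb H)}\le C_b\|Y^{b+1}\mathcal MW\|_{L^2(\mathbb H)}.\tag{11}$$

*Derivatives.* Return to $F\in C_c^\infty(\mathbb H)$. Call a function *controlled* if each of its polynomially weighted $L^2(\mathbb H)$ norms is bounded by a Schwartz seminorm of $F$.

The function $\partial_\xi^iW$ satisfies (9). Moreover, $\mathcal M\partial_\xi^iW-\partial_\xi^iF$ is a combination of the $\partial_\tau\partial_\xi^{i'}W$, $i'<i$, with coefficients polynomial in $\xi$. By (11) and induction, all $\partial_\xi^iW$ and $\partial_\tau\partial_\xi^iW$ are controlled.

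On unit $\tau$-intervals we have
$$\|v\|_{H^{a+2m_0}}\le C(\|P(D)v\|_{H^a}+\|v\|_{L^2}).$$
The expression $P(D)\partial_\xi^iW=\partial_\xi^i(F-TW)$ involves only one $\tau$-derivative of $W$. By induction on $a$, all derivatives of $W$ are controlled.

By Sobolev embedding, $F\mapsto W$ is continuous for the Schwartz topologies. It extends to $\mathcal S(\mathbb H)$ by density. The bounds are locally uniform in $y$, so the identity
$$\mathcal M_y^{-1}-\mathcal M_{y'}^{-1}=\mathcal M_y^{-1}(\mathcal M_{y'}-\mathcal M_y)\mathcal M_{y'}^{-1}$$
gives smooth dependence. ∎

## 6. Proof of the theorem

### 6.1 The operator in the slow variables

In the coordinates $(\rho,s,y)$,
$$\rho\,\partial_x=\partial_s,\qquad \rho^\nu\partial_z=\nu^{-1}(\rho\partial_\rho-s\partial_s).$$
Hence $A^\varepsilon(\rho v)=\mathcal Lv$, where
$$\mathcal L=\partial_s+\rho c+\sum_{j\in J}[e_j]\,Q_j,\qquad Q_j=\rho^{2j\nu-1}P_j\,\rho .$$
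Each $Q_j$ has order $2j$ in $\partial_s$, $\rho\partial_\rho$ and $\partial_y$. Its coefficients are smooth in $(\kappa,\rho,s,y)$ down to $\rho=0$.

The coefficient $p_j^\pm$ of $D_s^{2j}$ at $s=\pm1$ is the principal symbol of $P_j$ at the covector $\rho^{\nu-1}dx\mp\nu^{-1}dz$. This covector never vanishes. So $\operatorname{Re}p_j^\pm>0$ for $\varepsilon<\varepsilon_0$, including at $\rho=0$.

By (3), $\rho\partial_\rho\log\sigma_i$ is an affine combination of the quantities $\rho/(\rho+\varepsilon^{\lambda_l})=[(\lambda-\lambda_l)_+]$, which are monomials in $\sigma$. Thus $\rho\partial_\rho$ acts on functions of $\sigma$ as a vector field
$$Z=\sum_iZ_i(\sigma)\,\sigma_i\partial_{\sigma_i}$$
with polynomial $Z_i$. We replace $\rho\partial_\rho$ by $Z$ and **treat $(\sigma,y)\in\mathcal P$ as independent variables**. Note that $Z$ maps each monomial to a smooth multiple of itself.

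The Newton polygon has no vertex over an odd integer greater than $1$. Its height over $2j$ is therefore $\gamma_1+2\gamma_2+\dots+2\gamma_j$. Put
$$\mu_j=\delta_1\delta_2^2\cdots\delta_j^2,\qquad \beta_j=[e_j]/\mu_j,\qquad q_j=\delta_{j+1}/\delta_j,\qquad \Lambda_k=\mu_k\delta_k^{-2k}.$$
For $j\notin J$ set $\beta_j=0$ and $p_j^\pm=p_j^0=\mathrm{Id}$; in that case $q_j=1$. The other $\beta_j$ and all $q_j$ are monomials in $\sigma$, and $\beta_m=1$.

Condition (7) holds on $\mathcal P$. Indeed, let $j\in J$ with $j<m$. If $\gamma_{j+1}(\lambda)>\gamma_j(\lambda)$, then $(2j,e_j(\lambda))$ is a vertex of the polygon. So the exponent functions of $\beta_j$ and $q_j$ have product zero. Both are affine on $[\lambda_i,\lambda_{i+1}]$, so one of them vanishes identically there. By (4), the corresponding monomial contains neither $\sigma_i$ nor $\sigma_{i+1}$. The definition of $\mathcal Q$ now gives (7).

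In the notation of Section 4, direct multiplication gives
$$\frac{[e_j]\delta_k^{-2j}}{\Lambda_k}=\beta_j\pi_{jk},\qquad \frac{\delta_k^{-1}}{\Lambda_k}=\pi_{0k},\qquad \delta_1\cdots\delta_{i-1}\,w_k\,\delta_k^{1-i}=\omega_{ik}.\tag{12}$$

### 6.2 The outer part

Near $s=\pm1$ use $t=t_\pm$, so that $\partial_s=\iota\partial_t$ with $\iota=\mp1$. When acting on layer terms, cut off the coefficients of $c$ and $Q_j$ in $t$, leaving them unchanged for $t\le1/2$. They are then defined for all $t\ge0$. Define $\mathcal L_k^\pm$ by
$$\mathcal L\big[w_kV(\sigma,y,t/\delta_k)\big]=w_k\Lambda_k\,(\mathcal L_k^\pm V)(\sigma,y,t/\delta_k).$$
Explicitly, divide $\mathcal L$ by $\Lambda_k$ and substitute
$$t\to\delta_k\theta,\qquad \partial_t\to\delta_k^{-1}\partial_\theta,\qquad Z\to Z+\frac{Zw_k}{w_k}-\frac{Z\delta_k}{\delta_k}\,\theta\partial_\theta .$$
By (12) and Taylor's formula at $t=0$,
$$\mathcal L_k^\pm=L_k^\pm(D_\theta)+\delta_k\mathcal R_k^\pm .$$
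Here $L_k^\pm$ is the polynomial of Section 4 with $p_j=p_j^\pm$. The remainder $\mathcal R_k^\pm$ is a differential operator in $\partial_\theta,Z,\partial_y$ that preserves $C^\infty(\mathcal P;\mathcal S(\mathbb R_+))$.

For $\mathbf u=(U,V_k^\pm)$, define
$$\mathbf A\mathbf u=\Big(\mathcal LU,\quad \mathcal L_k^\pm V_k^\pm,\quad \delta_1\cdots\delta_{i-1}\,\partial_t^{i-1}U|_{s=\pm1}+\Gamma_i(V^\pm)\Big)_{1\le i,k\le m}.$$
By (12), the last components are the Dirichlet traces of the bracket in (5), multiplied by $\delta_1\cdots\delta_{i-1}$.

The monomial $\delta_1$ divides every $\delta_k$ and every $[e_j]$. Hence $\mathbf A=\mathbf A_0+\delta_1\mathbf A_1$, where $\mathbf A_1$ is as in Lemma 2 and
$$\mathbf A_0\mathbf u=\Big((\partial_s+\rho c)U,\quad L_k^\pm(D_\theta)V_k^\pm,\quad \mathbf 1_{i=1}U|_{s=\pm1}+\Gamma_i(V^\pm)\Big).$$
A $C^\infty(\mathcal P)$-linear right inverse of $\mathbf A_0$ is obtained in three steps.

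1. Find $V^-$ from Lemma 3 with $\iota=1$, matching the traces $i\ge2$ at $s=-1$.
2. The trace $i=1$ now prescribes $U|_{s=-1}$. Integrate the equation for $U$.
3. Find $V^+$ from Lemma 3 with $\iota=-1$, matching all traces at $s=1$.

Apply Lemma 2 with $\delta=\delta_1$ and $\mathbf f=(f,0,0)$. We then make two flat modifications, which keep the error flat.

First, multiply $\mathbf u$ by $\chi(h/\rho)$. This is a flat change because, by (2) and (4), $\delta_1\ne0$ wherever $h/\rho\ne0$.

Second, let $g_i^\pm$ be the resulting flat trace errors. Subtract $g_i^\pm\chi(\theta)\theta^{i-1}/(i-1)!$ from $V_i^\pm$. Since $\omega_{ii}=1$, all traces now vanish.

Define $u_{\rm out}$ by (5). It is smooth, it lies in $H_0^m(\Omega)$, and
$$f-A^\varepsilon u_{\rm out}=(1-\chi(h/\rho))f+F_0(\sigma,y,s)+\sum_{\pm,k}\chi(t_\pm)\,w_k\Lambda_k\,F_k^\pm(\sigma,y,t_\pm/\delta_k).\tag{13}$$
Here $F_0$ and the $F_k^\pm$ are flat, and are supported where $h/\rho\le1/2$ and $(\rho^\nu,y)\in K$.

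We have included in $F_0$ the commutators of $\mathcal L$ with $\chi(t_\pm)$. These are supported in $t_\pm\ge1/4$. There, for any Schwartz profile $V$ and any $M$, the function $\delta_k^{-M}V(\sigma,y,t_\pm/\delta_k)$ extends smoothly by zero to $\delta_k=0$. So the commutators are flat.

By (2) and (C),
$$\delta_1\le C\,h/\rho\qquad(\rho\ge h).\tag{14}$$
Each derivative in the original variables costs at most a fixed power of $\varepsilon$. In a tube of the second kind, (13) is therefore $O(\varepsilon^\infty)$ in $C^\infty$, and Lemma 1 finishes the proof. From now on the tube is of the first kind.

### 6.3 The error is Schwartz in the inner variables

Put $R=\rho/h=(\xi^\nu+\tau)^{1/\nu}$. Call a smooth function of $(\kappa,y,\xi,\tau)$ on $R\ge1$, $\kappa\ge0$ *tempered* if each of its derivatives is bounded by a constant times a power of $R$. Call it a *unit* if it is positive and its inverse is also tempered. By (3),
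$$[\varphi]=[\varphi]^*\,R^{b'}\prod_i(1+R\,\varepsilon^{\lambda_*-\lambda_i})^{b_i}.\tag{15}$$
So $[\varphi]/[\varphi]^*$ is a unit. In particular the $\sigma_i$ are tempered, as is $s=\xi/R$.

We have $\tau=R^\nu(1-s^\nu)$. On $t_\pm\le1/2$ it follows that
$$t_\pm/\delta_k=\varpi_k^\pm\,\tau/\delta_k^*$$
for some unit $\varpi_k^\pm$. Each layer term in (13) is thus $w_k^*\Lambda_k^*$ times the value at $\theta=\tau/\delta_k^*$ of
$$H(\kappa,y,\xi,\tau,\theta)=(\text{unit})\cdot\chi(t_\pm)\,F_k^\pm(\sigma,y,\varpi_k^\pm\theta).$$

Write $F_k^\pm$ as $\delta_1^M$ times a smooth Schwartz profile, and use (C), (14) and the chain rule. For every derivative $\partial^\alpha$ in all the variables and every $b\ge0$, we get
$$|\theta^b\partial^\alpha H|\le C_{M,\alpha,b}\,R^{C_{\alpha,b}-M},$$
where the exponent $C_{\alpha,b}$ does not depend on $M$. By its support properties, $H$ extends smoothly by zero. It is therefore smooth in $(\kappa,y)$ with values in Schwartz functions of $(\xi,\tau,\theta)$.

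If $k\le m_0$, then $\delta_k^*=w_k^*=\Lambda_k^*=1$, and we substitute $\theta=\tau$ in $H$. If $k>m_0$, then $\delta_k^*$ is a positive power of $\kappa$, and we substitute $\tau=\delta_k^*\theta$. The same estimate applies to $F_0$. The first term of (13) is smooth and supported in $R\le4$. Hence
$$f-A^\varepsilon u_{\rm out}=G_0(\kappa,y,\xi,\tau)+\sum_{k>m_0}w_k^*\Lambda_k^*\,G_k(\kappa,y,\xi,\tau/\delta_k^*),\tag{16}$$
with $G_0,G_k\in C^\infty([0,\kappa_0)\times O;\mathcal S(\mathbb H))$, compactly supported in $y$.

### 6.4 The inner part

Choose $\psi\in C_c^\infty(I)$ equal to $1$ near $0$ and near the projection of $K$ to $I$. Cut off the coefficients of $c$ and $P_j$ in $z$, leaving them unchanged on $\operatorname{supp}\psi$. They are then defined on all of $\{x^\nu\le z\}$.

We have $h\partial_x=T$ and $h^\nu\partial_z=\partial_\tau$, and $h$ is a positive power of $\kappa$. Since $\nu\ge2$, Taylor's formula in $\kappa$ gives
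$$hA^\varepsilon=T+hc+\sum_{j\in J}[e_j]^*\big(p_j^0(y)D_\tau^{2j}+\kappa\mathcal R_j\big).$$
Each $\mathcal R_j$ has order at most $2j$ in $\partial_\xi,\partial_\tau,\partial_y$. Its coefficients are smooth, with all derivatives polynomially bounded in $(\xi,\tau)$.

On the term $W_0$, this operator is $\mathcal M_y$ plus $\kappa$ times a differential operator with such coefficients.

Now let it act on $w_k^*W_k(\kappa,y,\xi,\tau/\delta_k^*)$, with $k>m_0$, and divide by $w_k^*\Lambda_k^*$. The identities (12) also hold with stars. So we obtain $L_k^0(D_\theta)$ plus $\kappa$ times a differential operator of the same kind. Here $L_k^0$ and $\Gamma_i^0$ are the objects of Section 4 built from $\iota=-1$, the $p_j^0$, and the values of $q_j^*,\beta_j^*$ at $\kappa=0$.

These values satisfy (7), by the vertex argument of §6.1. The value of $q_{m_0}^*$ is zero. Hence $\pi_{0k}^*$ is divisible by $\kappa$, and the transport term belongs to the remainder.

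The Dirichlet traces of the bracket in (6), multiplied by $\delta_1^*\cdots\delta_{i-1}^*$, are
$$\delta_1^*\cdots\delta_{i-1}^*\,\partial_\tau^{i-1}W_0|_{\tau=0}+\sum_{k>m_0}\omega_{ik}^*\,\partial_\theta^{i-1}W_k|_{\theta=0}.$$
At $\kappa=0$ they reduce to
$$\partial_\tau^{i-1}W_0|_{\tau=0}\quad(i\le m_0),\qquad \mathbf 1_{i=m_0+1}\,\partial_\tau^{m_0}W_0|_{\tau=0}+\Gamma_i^0(0,\dots,0,W_{m_0+1},\dots,W_m)\quad(i>m_0).$$

So the equations and traces for $(W_0,W_k)$ form an operator $\mathbf A_0+\kappa\mathbf A_1$ over $\mathcal B=[0,\kappa_0)\times O$, with $\mathbf A_0$ triangular. To invert $\mathbf A_0$ on the right, first find $W_0$ by Lemma 4. Then find the $W_k$ by Lemma 3 with $k_0=m_0$. In this second step $\xi$ is a passive variable, and Schwartz dependence on it is preserved because the solution operator is linear and continuous.

Apply Lemma 2 with $\delta=\kappa$ and data $(G_0,G_k,0)$. Remove the flat trace errors as in §6.2, correcting $W_0$ for $i\le m_0$ and $W_i$ for $i>m_0$. Define $u_{\rm in}$ by (6). It lies in $H_0^m(\Omega)$.

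The commutator of $A^\varepsilon$ with $\psi$ is supported where $R\ge c_0/h$. There all the profiles are $O(\varepsilon^\infty)$ with all derivatives. Also, $\psi=1$ on the support of (16). Hence
$$A^\varepsilon(u_{\rm out}+u_{\rm in})-f=O(\varepsilon^\infty)\quad\text{in }C^\infty(\overline\Omega).$$
Lemma 1, applied to $u^\varepsilon-u_{\rm out}-u_{\rm in}$, proves the theorem. ∎

## 7. Proof of the corollary

(a) Let $\rho$ be bounded below. Then $u_{\rm in}=O(\varepsilon^\infty)$. By (3), $[\varphi]$ is $\varepsilon^{\varphi(0)}$ times a smooth positive function of $(\rho,\kappa)$. Near $s=\pm1$, $t_\pm$ is a smooth positive multiple of the distance to the boundary. In the $k$-th layer term, write that distance as $\varepsilon^{\gamma_k(0)}\theta$. Then expand (5) in $\kappa$ by Taylor's formula.

(b) The proof of Lemma 2 and (C) give $|u_{\rm out}-u^{(M)}|\le C\rho\delta_1^M$ for $\rho\ge h$. Also, $|u_{\rm in}|\le C_bh(1+R)^{-b}$ for every $b$. By (15), $\delta_1$ is a unit, so $\delta_1\ge c_0R^{-C}$ for $R\ge1$. This gives the first bound. The second follows because $u_{\rm out}=0$ for $\rho\le h$.

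(c) For $k>m_0$ we have $w_k^*\le(\delta_k^*)^{m_0}$. So the terms of $u_{\rm out}/h$ and $u_{\rm in}/h$ with $k>m_0$ tend to zero locally uniformly, together with their $\tau$-derivatives of order less than $m_0$. By (15), the other terms are smooth down to $\kappa=0$, with polynomially bounded derivatives. Thus the limit $\Psi$ exists and satisfies the boundary conditions. Passing to the limit in distributions gives the equation.

For uniqueness, note that the reflection $\xi\mapsto-\xi$ turns the formal adjoint of $\mathcal M_y$ into an operator covered by Lemma 4. Integrating by parts against its Schwartz solutions shows that the difference of two solutions $\Psi$ is orthogonal to all of $\mathcal S(\mathbb H)$.

(d) A family of boundary layer type converges pointwise in $\Omega$ to a function in $C^\infty(\overline\Omega)$. By (b), $u^\varepsilon$ converges to the solution $u^0$ of $(\partial_x+c)u^0=f|_{\kappa=0}$ that vanishes at $x=-\rho$. This solution satisfies
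$$u^0(0,z,y)=z^{1/\nu}f(0,0,y)|_{\kappa=0}+O(z^{2/\nu}).$$
It is not differentiable at $z=0$ when the leading coefficient is nonzero. ∎
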